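# Faster Pattern Matching with Edits: Beyond Landau and Vishkin

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pattern matching with edits asks for the starting positions of all fragments of a length-$n$ text that are within edit distance $k$ of a length-$m$ pattern. The best known running times are $O(nk)$ [Landau and Vishkin, 1989] and $\tilde O(n+k^3\cdot n/m)$ [Kociumaka, 2026]. We give a Las Vegas algorithm with running time
$$\tilde O\big(n+nk\cdot (k/m)^{1/4}\big).$$
It is polynomially faster than both for $m^{3/7+\varepsilon}\le k\le m^{1-\varepsilon}$, and it takes $\tilde O(k^{11/4}\cdot n/m)$ time for all $k\ge\sqrt m$.

We also give a reduction from 4-Orthogonal Vectors. Under the corresponding hypothesis, the natural target $\tilde O(n+k^2\cdot n/m)$ is unattainable: the exponent of $k$ cannot drop below $8/3$, and the exponent $1/4$ above cannot be raised beyond $1/3$.

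## 1 Introduction

Searching a text for the fragments that resemble a pattern is a basic task on strings. The usual measure of resemblance is the *edit distance* $\delta_E$, which counts insertions, deletions, and substitutions. Given a pattern $P$ of length $m$, a text $T$ of length $n$, and a threshold $k$, a fragment $T[i..j)$ with $\delta_E(P,T[i..j))\le k$ is a *$k$-error occurrence* of $P$. We want to compute the set $\mathrm{Occ}_k(P,T)$ of the starting positions of these occurrences.

**Upper Bounds.** Landau and Vishkin [LV89] solved the problem in $O(nk)$ time, and Cole and Hariharan [CH02] in $O(n+k^4\cdot n/m)$ time. Charalampopoulos, Kociumaka, and Wellnitz [CKW20] proved that a pattern with many occurrences is almost periodic, and used this to extend the latter bound to compressed and dynamic strings. They later reached $\tilde O(n+k^{3.5}\cdot n/m)$ [CKW22].

Very recently, Kociumaka [Koc26] obtained $O(n+k^3\log^2k\cdot n/m)$. He asked what happens for $m^{1/3+\varepsilon}\le k\le m^{1-\varepsilon}$, and whether the exponent 3, which Cole and Hariharan believed to be the right one, can be lowered. For $k\ge\sqrt m$, none of these results improves on $O(nk)$. We improve on both bounds.

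**Main Theorem 1.** *Given a pattern $P$ of length $m$, a text $T$ of length $n\ge m$, and a positive integer $k\le m$, a Las Vegas algorithm computes $\mathrm{Occ}_k(P,T)$ in expected time $\tilde O(n+nk^{5/4}/m^{1/4})$.*

**Lower Bounds.** The known conditional lower bound is $k^{2-o(1)}\cdot n/m$. It is inherited from computing a single edit distance [BI18, CKW22], and it suggests $\tilde O(n+k^2\cdot n/m)$ as the final goal. We show that pattern matching is harder than that, conditionally.

In the 4-Orthogonal Vectors problem (4-OV), we are given four sets of $N$ vectors in $\{0,1\}^d$. We seek one vector from each set such that no coordinate equals 1 in all four. The *4-OV Hypothesis* states that, for some $d=N^{o(1)}$, this requires $N^{4-o(1)}$ time, even with randomization.

**Main Theorem 2.** *Fix $\kappa\in(3/8,1)$ and $\varepsilon>0$. Unless the 4-OV Hypothesis fails, no algorithm decides whether $\mathrm{Occ}_k(P,T)\neq\emptyset$ in time*
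$$O\big(\min\{k^{8/3},\,k^{4/3}m^{2/3}\}^{1-\varepsilon}\big)$$
*on all instances with $n=\Theta(m)$ and $m^{\kappa-\varepsilon}\le k\le m^{\kappa+\varepsilon}$.*

The hypothesis has traditionally been justified by the Strong Exponential Time Hypothesis [Wil05], refutations of which were announced in October 2026 (see [Chu26]). We are not aware of a refutation of the 4-OV Hypothesis as stated here. The reduction itself (Theorem 5.1) is unconditional.

**What Remains Open.** For $n=\Theta(m)$ and $k=\sqrt m$, the complexity was known to lie between $k^2$ and $k^3$. Our results place it between $k^{8/3}$ (conditionally) and $k^{11/4}$. We do not close this gap. We also obtain no improvement over [Koc26] for $k\le m^{3/7}$, and our algorithm needs the strings to be given explicitly.

### Technical Overview

**Gaining Structural Insights.** A row of the dynamic-programming table is determined by its local minima, which we call *valleys*. Along each diagonal, the relevant values increase only $O(k)$ times, and the Landau–Vishkin algorithm pays for every increase. We show that, apart from an affordable number of exceptions, each valley in a typical row can be charged to $\theta\approx(m/k)^{1/4}$ increases. This fails only where both strings are locally within $O(\theta)$ edits of strings with a common period of length at most $\theta$. There, the table is invariant under translation, except near $O(\theta^2)$ diagonals.

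**The Algorithm.** If few starting positions survive a filter, we verify them. Otherwise, both strings consist of $\tilde O(k)$ phrases from a small dictionary. This lets us tile the table with $\tilde O(k^2)$ boxes whose distance matrices are precomputed. We cross each box in time proportional to its number of valleys. Translation invariance lets us cross whole periodic regions at once.

Reusing distance matrices of boxes is a known technique for compressed strings [HLLW13, Tis15, GK25]. Our filter is the marking argument of [CKW20]. The split into rare and frequent fragments resembles the dense–sparse split of [CDGKS20]. Our main diagonals are a local analogue of the rails of [Koc26].

**The Reduction.** Both strings are almost periodic, and each period carries one vector. An alignment is forced to drift from one period shift to the next, and it may choose when to do so. While it drifts, each period tests a new pair of vectors stored in the common period. Enumerating tuples through periodic shifts is an idea from lower bounds for compressed strings [ABBK17].

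## 2 Preliminaries

**Strings.** We write $\mathrm{per}(X)$ for the shortest period of $X$. A string is *primitive* if it is not a proper power. By the periodicity lemma, if $R$ is primitive, then every substring of $R^\infty=RR\cdots$ of length at least $2|R|$ has shortest period $|R|$. We write $\delta_E(X,{}^*R^*)$ for the least edit distance between $X$ and a substring of $R^\infty$.

The notation $\tilde O$ hides factors polylogarithmic in $n$. After $\tilde O(n)$ preprocessing, longest common prefixes of fragments of $P$ and $T$ can be computed in constant time.

**Fact 2.1** ([LV89], [CKW20, Lemmas 6.1, 6.2, 6.5]).

(a) *For an interval $I$ of length $O(k)$, the set $\mathrm{Occ}_k(P,T)\cap I$ can be computed in $O(k^2)$ time.*

(b) *Given a fragment $X$ and a primitive fragment $R$ with $|R|\le d$, in $O(d^2)$ time one can test whether $\delta_E(X,{}^*R^*)\le d$ and, if so, find an optimal alignment.*

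**Fact 2.2** ([CKW20, Theorems 5.1 and 5.2(a)]). *There is a constant $c_0$ with the following property. Let $|Y|\le\frac32|X|$ and $1\le\theta\le|X|$, and suppose that $\mathrm{Occ}_\theta(X,Y)$ meets $N>c_0\theta$ intervals $[j\theta..(j+1)\theta)$. Then some primitive $R$ satisfies $\delta_E(X,{}^*R^*)<2\theta$ and $|R|\le c_0|X|/N$.*

Indeed, the first theorem yields $R$ with $|R|\le|X|/128\theta$. After trimming $Y$ to the occurrences, the second places all starting positions within $6\theta$ of multiples of $|R|$. Hence $N=O(|X|/|R|)$.

**The Alignment Graph.** Let $\delta_D$ denote the edit distance without substitutions. Inserting a fresh letter $\diamond$ before every letter of two strings makes their distance $\delta_D$ exactly twice the original distance $\delta_E$ [Tis07]. We therefore work with $\delta_D$ and assume that $n$ is even. For the analysis, we pad $T$ on both sides with infinitely many letters that do not occur in $P$.

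The *alignment graph* is undirected and has a vertex $(x,y)$ for each *row* $x\in[0..m]$ and *column* $y\in\mathbb Z$. Neighbors in a row or column are joined by an edge of cost 1. If $P[x]=T[y]$, then $(x,y)$ and $(x+1,y+1)$ are joined by an edge of cost 0. The *diagonal* of a vertex is $\mathrm{diag}(x,y):=y-x$.

We use the following standard properties. Always $\mathrm{dist}(a,b)\ge|\mathrm{diag}\,a-\mathrm{diag}\,b|$, with equality if $a$ and $b$ are incomparable coordinatewise. If $(x,y)\le(x',y')$, then their distance is $\delta_D(P[x..x'),T[y..y'))$. In both cases, some shortest path is monotone in each coordinate.

A *wavefront* with source set $\Sigma$ is a function $F(z)=\min_{a\in\Sigma}(v(a)+\mathrm{dist}(a,z))$, where all numbers $v(a)-\mathrm{diag}\,a$ have the same parity. Along a *line*, that is, a row or a column, $F$ changes by $\pm1$ in each step. We order each line by diagonals and call these steps *ascents* and *descents*. A *valley* is a local minimum along a line.

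Our goal is to evaluate the wavefront $D$ whose sources are the vertices $(0,y)$ for even $y\in[0..n]$, all of value 0. It is non-decreasing along diagonals, and
$$D(x+1,y+1)=1+\min\{D(x+1,y),D(x,y+1)\}\quad\text{if }P[x]\ne T[y].\tag{1}$$
A *$k$-valley* is a valley of $D$ that has value at most $k$ and a column in $[0..n]$.

**Boxes.** For fragments $X=P[x_1..x_2)$ and $Y=T[y_1..y_2)$, the *box* $X\times Y$ consists of the vertices $[x_1..x_2]\times[y_1..y_2]$. Its *input* consists of its left and top sides, and its *output* consists of its bottom and right sides. Each diagonal meeting the box has one input vertex and one output vertex, so we index both by diagonals.

Let $M(\sigma,j)$ denote the distance from input vertex $\sigma$ to output vertex $j$. By planarity, $M$ is Monge: for $\sigma<\sigma'$, the difference $M(\sigma,j)-M(\sigma',j)$ is non-decreasing in $j$.

Suppose that $F=D$, or that all sources of $F$ lie on the input of a box containing $X\times Y$. Then every output vertex is reached by an optimal path through the input. Thus, the restrictions $f$ and $g$ of $F$ to the input and the output satisfy
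$$g(j)=\min_\sigma\big(f(\sigma)+M(\sigma,j)\big).\tag{2}$$

An *oracle* for a box returns, given $\sigma$ and an interval $J$, the minimum of $M(\sigma,\cdot)$ on $J$ and its position in $\tilde O(1)$ time.

**Fact 2.3** ([Tis07, Tis15, KMNS17]). *The matrix of a box $X\times Y$ has a representation of size $O(|X|+|Y|)$. If the box is cut in two along a line, then its representation and an oracle can be built from the representations of the two parts in $\tilde O(|X|+|Y|)$ time.*

Tiskin's seaweed product provides the representation and access to single entries. The structure of [KMNS17] adds range minima for any Monge matrix with such access.

## 3 Structural Insights into the Alignment Graph

In Sections 3 and 4, we assume $n=\Theta(m)$ and $m^{1/3}\le k\le m$, and we set
$$\theta:=4\lceil(m/k)^{1/4}\rceil.$$
Then $\theta^2=O(k)$, and $k^2\theta^3=\Theta(mk/\theta)$ is our target running time.

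For a primitive string $R$ of length $r\le\theta$, we call a string $Z$ *$R$-regular* if $\delta_E(Z,{}^*R^*)\le3\theta$. We show that a box has few valleys unless its surroundings are regular.

**Theorem 3.1.** *For every integer $\lambda\ge1$, there is a set $E_\lambda$ of $O(\lambda mk/\theta)$ vertices such that every box $X\times Y$ with $|X|,|Y|\le\lambda$ satisfies at least one of the following.*

(a) *The box contains $O(\lambda\theta^3+\lambda^2/\theta)$ $k$-valleys outside $E_\lambda$.*

(b) *We have $\lambda\ge200\theta^3$, and the fragments $X$ and $Y$, each extended by $\lambda$ letters on both sides, are $R$-regular for a common $R$.*

We first study regular boxes and then prove the theorem.

### 3.1 Characterization of the Periodic Case

An optimal alignment cuts an $R$-regular fragment into $O(\theta)$ pieces, each of which is a substring of $R^\infty$ or a single letter. We call the endpoints of the pieces *seams*. In particular, both ends of the fragment are seams.

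Among disjoint fragments of an $R$-regular string, at most $3\theta$ are not substrings of $R^\infty$. Considering $6\theta+1$ fragments of length $2\theta$, we see that a regular string of length at least $14\theta^2$ determines $R$ up to rotation.

A position $x$ of $P$ is *calm* (for $R$) if $P[x-4r^2..x+4r^2)$ exists and is a substring of $R^\infty$. The same definition applies to $T$. Every position of a regular fragment that is more than $4r^2$ away from all seams is calm.

A vertex $z$ is calm if both of its coordinates are. Its *window* consists of the vertices at $\ell_\infty$-distance less than $4r^2$ from $z$. A diagonal of the window is *main* if the two periodic fragments are in phase along it. Exactly every $r$-th diagonal is main. Since $R$ is primitive, no other diagonal has $r$ consecutive cost-0 edges in the window.

**Lemma 3.2.** *Let $z$ denote a calm vertex.*

(a) *Every shortest path from $z$ to a vertex outside its window meets a main diagonal inside the window.*

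(b) *If $z$ is a valley of a wavefront with no source in the window, then $z$ lies on a main diagonal.*

*Proof.* (a) Suppose not. Then, while in the window, the path stays strictly between two consecutive main diagonals. It therefore reaches a vertex $z'$ of the window exactly $3r^2$ rows away from $z$. With $c$ edges of cost 1, it advances fewer than $(c+1)r$ rows, so its cost up to $z'$ is at least $3r$. However, walking to an adjacent main diagonal, following it, and walking to $z'$ costs less than $2r$. This is a contradiction.

(b) Let $z_0$ be the first vertex on a main diagonal along an optimal path from $z$ to a source. Let $z_1$ be the vertex of that diagonal on the line along which $z$ is a valley. Since $\mathrm{dist}(z_0,z_1)=0$, we have $F(z)\ge F(z_1)+|\mathrm{diag}\,z-\mathrm{diag}\,z_1|$. Unless $z=z_1$, this forces $F$ to decrease in every step from $z$ to $z_1$, so $z$ is not a valley. ∎

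For the rest of this subsection, fix a box $X\times Y$ with $R$-regular sides, and set $\rho:=20\theta$.

**Lemma 3.3.**

(a) *Any two vertices $a,b$ of the box satisfy $\mathrm{dist}(a,b)\le|\mathrm{diag}\,a-\mathrm{diag}\,b|+\rho$.*

(b) *Let $F$ denote a wavefront with sources $\Sigma$ on the input, and set $f_\Sigma(d):=\min_{\sigma\in\Sigma}(v(\sigma)+|d-\sigma|)$. Suppose that $f_\Sigma$ has at most $e$ descents, or at most $e$ ascents, on an interval of diagonals. Then, on every line of the box, $F$ has at most $e+\rho/2+1$ valleys in this interval.*

*Proof.* (a) We may assume $a\le b$. After trimming the longer of the two corresponding fragments, we may also assume that their lengths are equal. Each is within $\delta_D$-distance $6\theta$ of a substring of $R^\infty$. The lengths of these two substrings differ by at most $6\theta$, so their distance is at most $6\theta+2r$. The total is at most $20\theta$.

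(b) By (a), we have $f_\Sigma(\mathrm{diag}\,z)\le F(z)\le f_\Sigma(\mathrm{diag}\,z)+\rho$ throughout the box. Hence, on any interval, $F$ has at most $\rho/2$ more descents than $f_\Sigma$, and likewise for ascents. Any two valleys are separated by an ascent and a descent. ∎

A diagonal $y-x$ is *critical* if $x$ is a seam of $X$ and $y$ is a seam of $Y$. There are $O(\theta^2)$ critical diagonals. The diagonals within distance $12r^2+\rho$ of a critical one form maximal intervals, which we call *guards*. We call the intervals between consecutive guards *stretches*.

**Lemma 3.4.** *If $\sigma$, $j$, $\sigma+r$, and $j+r$ lie in one stretch, then $M(\sigma+r,j+r)=M(\sigma,j)$.*

*Proof.* Let $\pi$ be a shortest path from $\sigma$ to $j$ inside the box. By Lemma 3.3(a), its diagonals stay within $\rho/2$ of the stretch. They are thus more than $12r^2$ away from all critical diagonals.

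Call a vertex *$t$-close to $X$* if its row is within distance $t$ of a seam of $X$. Define closeness to $Y$ in the same way using columns. A vertex of $\pi$ that is $5r^2$-close to $X$ is neither equal nor adjacent to one that is $5r^2$-close to $Y$, as otherwise its diagonal would be within $10r^2+1$ of a critical one.

Consider vertices $u,u'\in\pi$ that are $r$-close to $X$ and to $Y$, respectively. Between them, $\pi$ has a vertex $z$ that is $5r^2$-close to neither. This vertex is calm, and $u'$ lies outside its window. By Lemma 3.2(a), $\pi$ meets a main diagonal between $z$ and $u'$, at a vertex that is $r$-close to neither $X$ nor $Y$.

Cutting $\pi$ at such vertices, we obtain subpaths of two kinds.

- If a subpath has no vertex $r$-close to $Y$, we shift it by $r$ columns to the right.
- Otherwise, it has no vertex $r$-close to $X$, and we shift it by $r$ rows upwards.

By periodicity, both shifts preserve all edge costs. The two images $(x,y+r)$ and $(x-r,y)$ of a cut vertex $(x,y)$ are joined by $r$ cost-0 edges of a main diagonal. Hence, the shifted subpaths form a walk with the same cost as $\pi$.

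The sides of the box are seams, so each endpoint of $\pi$ moves along its own side, and its diagonal grows by $r$. This proves $M(\sigma+r,j+r)\le M(\sigma,j)$. Shifting in the opposite directions proves the reverse inequality. ∎

### 3.2 The Non-Periodic Case

For $\lambda<200\theta^3$, alternative (a) of Theorem 3.1 is trivial. So fix $\lambda\ge200\theta^3$.

Partition the diagonals into *groups* of $\theta/4$ consecutive ones. Only $O(m/\theta)$ groups contain $k$-valleys. For a group $G$ and $0\le i\le m/\lambda$, the *tile* $(G,i)$ consists of the vertices with a diagonal in $G$ and a row in $[i\lambda..(i+1)\lambda)$.

The tile is *open* if the rows $(i-4)\lambda$ and $(i+5)\lambda$ exist and are joined by a monotone path of cost at most $\theta$ that starts within $\theta$ diagonals of $G$. Here, monotone means non-decreasing in both coordinates. Otherwise, the tile is *closed*.

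**Lemma 3.5.** *The closed tiles contain $O(\lambda mk/\theta)$ $k$-valleys in total.*

*Proof.* Fix $G$, and let $i_1<\dots<i_t$ be the indices of its closed tiles. The first nine and the last two of them have $O(\lambda\theta)$ vertices in total. For $10\le s\le t-2$, set $x_0:=(i_{s-5}-4)\lambda$ and $x_1:=(i_s+2)\lambda$. Both rows exist. With $\hat D:=\min\{D,k\}$, define
$$\Delta_s:=\sum_{d\text{ within }\theta/2\text{ of }G}\big(\hat D(x_1,x_1+d)-\hat D(x_0,x_0+d)\big).$$

**Claim.** *Along every line, the tile $(G,i_s)$ has at most $4\Delta_s/\theta$ $k$-valleys.*

*Proof.* Write $g(d)$ for the value of $D$ on this line at diagonal $d$, and set $f(d):=D(x_0,x_0+d)$. Suppose that there are $p\ge1$ such valleys. Let $d^*$ be the diagonal of a median one, and set $v:=g(d^*)\le k$.

An optimal monotone path to this valley meets row $x_0$ on some diagonal $d_0$. From there on, it costs more than $\theta$, because $(G,i_{s-5})$ is closed. Hence
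$$f(d_0)\le v-\max\{\theta,|d_0-d^*|\}.$$
Moving from $d_0$ towards $d^*$ if necessary, we find $d'$ with $|d'-d^*|\le\theta$ and $f(d')\le v-\theta$. By symmetry, assume $d'\ge d^*$.

Let $\theta/4<a\le\theta/2$. Then $|d^*+a-d'|\le\theta-a$, so $f(d^*+a)\le v-a$. On the other hand, at least $p/2$ valleys lie in $[d^*..d^*+a)$, and each is followed by an ascent. Thus $g(d^*+a)\ge v-a+p$, where $v-a+p\le k$.

So $\hat D$ grows by at least $p$ on each of $\theta/4$ diagonals. On these diagonals, the line lies between rows $x_0$ and $x_1$, which gives $\Delta_s\ge p\theta/4$. ◁

The tile meets $O(\lambda)$ lines, so it has $O(\lambda\Delta_s/\theta)$ $k$-valleys. Each row belongs to $[x_0..x_1]$ for $O(1)$ values of $s$, and $\hat D$ grows by at most $k$ along a diagonal. Hence $\sum_s\Delta_s=O(\theta k)$, and each group contributes $O(\lambda k)$ $k$-valleys. ∎

Set $u:=\lceil\lambda/\theta\rceil$. A $k$-valley $(x,y)$ is *short-lived* unless $x+u\le m$ and $P[x..x+u)=T[y..y+u)$.

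**Lemma 3.6.** *There are $O(\lambda mk/\theta)$ short-lived $k$-valleys.*

*Proof.* Follow the diagonal of such a valley, of value $v$. Within $u$ steps, we reach row $m$ or a first mismatch. By monotonicity, the two adjacent diagonals have values at least $v+1$ there. So, by (1), the mismatch raises the value from $v$ to $v+2$. This happens $O(k)$ times on each of $O(m)$ diagonals. Each such event, and each end of a diagonal, accounts for at most $u$ valleys. ∎

*Proof of Theorem 3.1.* Let $E_\lambda$ consist of the valleys counted in Lemmas 3.5 and 3.6. The box meets tiles $(G,i)$ for at most two values of $i$. Let $C$ be a large constant. If, for both values, at most $C\theta^2$ of these tiles are open, then (a) holds.

Otherwise, fix $i$ with more open tiles, and set $X^+:=P[(i-4)\lambda..(i+5)\lambda)$. Each open tile yields a $\theta$-error occurrence of $X^+$. These occurrences lie in a fragment of length $11\lambda+O(\theta)\le\frac32|X^+|$, and they start in $\Omega(C\theta^2)$ different intervals $[j\theta..(j+1)\theta)$.

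For large enough $C$, Fact 2.2 gives a primitive $R$ with $\delta_E(X^+,{}^*R^*)<2\theta$ and $r:=|R|\le\lambda/10\theta^2$. Any one of the occurrences, say $Y^+$, then satisfies $\delta_E(Y^+,{}^*R^*)\le3\theta$. Moreover, $X^+$ and $Y^+$ extend $X$ and $Y$ by at least $\lambda$ letters on both sides. If $r\le\theta$, we obtain (b).

Suppose that $r>\theta$. For each row $x$ of the box, the fragment $P[x..x+u)$ has length at least $10\theta r$, so it contains a length-$2r$ substring of $R^\infty$. Its shortest period therefore exceeds $\theta$, and at most $\lambda/\theta+1$ of its exact occurrences start in the columns of the box. All other $k$-valleys in row $x$ are short-lived. This yields (a). ∎

## 4 Algorithm: Pattern Matching with Edits

### 4.1 Computing Structure in the Pattern and the Text

Our first step applies to the original strings, before the letters $\diamond$ are inserted.

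**Lemma 4.1** (`Dictionary`). *Suppose that $k\le m/8$ and $n\le\frac32m+k$. In $\tilde O(mk/\theta)$ time, we can compute either $\mathrm{Occ}_k(P,T)$ or all of the following:*

- *a fragment $T'$ of $T$ that contains all $k$-error occurrences of $P$;*
- *a set $\mathcal Q$ of $\tilde O(\theta)$ strings of total length $\tilde O(k\theta)$;*
- *factorizations of $P$ and $T'$ into $\tilde O(k)$ phrases, each identified with a fragment of $Q^\infty$ for some $Q\in\mathcal Q$.*

*Proof.* A *$p$-cell* is an interval $[jp..(j+1)p)$ of positions in $T$. Set $h:=\lceil m/k\theta\rceil$. A string is *frequent* if its exact occurrences in $T$ start in at least $h$ different $k$-cells, and *rare* otherwise. After sorting the suffixes of $T$ within each $k$-cell, binary searches list these cells for a given fragment of $P$, with one occurrence in each, in $\tilde O(m/k)$ time.

We halve $P$ recursively, level by level, and stop at frequent fragments and at single letters. Suppose that some level has $2k$ rare fragments, and fix $2k$ of them. Every $k$-error occurrence matches at least $k$ of these exactly, each displaced by at most $k$. For each of the fragments and each of its cells, we mark the $O(1)$ cells where the corresponding occurrence of $P$ could start. Only $O(h)$ cells receive $k$ marks. We verify them using Fact 2.1(a) in $O(hk^2)=O(mk/\theta)$ time, and we are done.

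Otherwise, we obtain, in $\tilde O(m)$ time, a factorization of $P$ into $z=O(k\log m)$ phrases, each frequent or a single letter. Assign to each frequent phrase $U$ the least $p$ of the form $2^ik$, with $i\ge0$, that satisfies $p\ge\mathrm{per}(U)$. The listed occurrences of $U$ start in at least $h/2$ of the $O(m/p)$ $p$-cells. This is clear for $p=k$. For $p>k$, it holds because occurrences are more than $p/2$ apart.

For each $p$, the greedy hitting-set algorithm thus selects $\tilde O(m/ph)=\tilde O(k\theta/p)$ cells such that every phrase assigned to $p$ has an occurrence starting in one of them. This takes $\tilde O(m\theta)$ time.

For each selected cell $[jp..(j+1)p)$, we add $T[jp..(j+4)p)$ to $\mathcal Q$, truncated at the end of $T$. This string contains the phrases of length at most $3p$ that start in the cell. The longer ones, if any, contain $V:=T[(j+1)p..(j+3)p)$ and have period at most $p$. By the periodicity lemma, they are all substrings of $V[0..\mathrm{per}(V))^\infty$, so we also add $V[0..\mathrm{per}(V))$.

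It remains to factorize the text. Every $k$-error occurrence is a concatenation of at most $z+2k$ strings that are substrings of phrases of $P$ or single letters. It also starts at or before position $\lfloor3m/4\rfloor$ and ends after it. From this position, we greedily take up to $z+2k$ such factors in each direction, using suffix trees of the phrases and of their reversals. Greedy parsing is optimal for a family closed under taking substrings, so the resulting fragment $T'$ contains all occurrences. Finally, we add to $\mathcal Q$ one string listing all single-letter phrases. ∎

We now replace $T$ with $T'$. We may assume $|T'|\ge m-k$, since otherwise there are no occurrences. We reverse all strings, insert the letters $\diamond$, and double $k$. The factorizations carry over, and it remains to find all $y$ with $D(m,y)\le k$.

**Parse Trees.** We decompose $P$ and $T$ recursively into *nodes*, using independent randomness for the two strings. A node of length $\ell\ge2$ is *cut* into two children whose lengths lie between $\ell/3$ and $2\ell/3$. Its *level* is $j:=\lfloor\log_{3/2}\ell\rfloor$, so children have smaller levels than their parent. At least $g_j:=\max\{1,\lfloor(3/2)^j/3\rfloor\}$ consecutive cut positions are allowed.

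For each $Q\in\mathcal Q$ and each level $j$, let $q_j$ be the least number of the form $2^i|Q|$, with $i\ge0$, that is at least $g_j$. Draw $s\in[0..q_j)$ uniformly at random. A position $c$ of $Q^\infty$ is a *$j$-candidate* if $g_j$ divides $(c-s)\bmod q_j$. Any $g_j$ consecutive positions contain a candidate, and each position is a candidate with probability at most $2/g_j$.

A level-$j$ node inside a phrase is cut at the first allowed $j$-candidate. Any other node is cut at a uniformly random allowed position. A node is *clean* if it lies inside a phrase and both of its endpoints arose by cutting nodes inside that phrase. All other nodes are *dirty*. Children of clean nodes are clean.

**Lemma 4.2.**

(a) *Conditioned on the random choices for higher levels and for the other string, a node of length $\ell$ is cut at any fixed position with probability $O(1/\ell)$.*

(b) *There are $\tilde O(k)$ dirty nodes.*

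(c) *The clean nodes of length $\Theta(\lambda)$ fall into $\tilde O(k\theta/\lambda+\theta)$ types. The type of a node determines its letters and its subtree.*

*Proof.* Part (a) holds by construction.

For (b), at each depth, $\tilde O(k)$ nodes straddle a phrase boundary. Hence, there are $\tilde O(k)$ maximal nodes inside phrases. Every dirty node inside a phrase shares an endpoint with its maximal ancestor inside that phrase, and the depth is $O(\log m)$.

For (c), the *type* of a clean level-$j$ node consists of $Q$, its starting position in $Q^\infty$ modulo $q_j$, and its length. The type determines the subtree because $q_{j'}$ divides $q_j$ for $j'\le j$.

Each endpoint of the node is a $j'$-candidate for some $j'>j$. For a fixed $j'$, any $g_j$ consecutive positions contain $O(1)$ positions congruent to $j'$-candidates modulo $q_j$. This is clear if $q_{j'}=q_j$. Otherwise, $q_{j'}<2g_{j'}$, and the $j'$-candidates form at most two residue classes.

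So there are $\tilde O(q_j/g_j)=\tilde O(|Q|/g_j+1)$ choices for the start, and then $\tilde O(1)$ choices for the end. Summing over $\mathcal Q$ proves the claim. ∎

**The Box Tree.** The root is $P\times T$. A box other than a $1\times1$ box is split along the cut of its longer side, with ties broken towards $P$. The two sides of every box are then within a factor of 3 of each other. The *size* of a box is the least power of two that bounds both sides. A box is *dirty* if both of its sides are dirty and it is not $1\times1$. There are $\tilde O(k^2)$ dirty boxes.

**Lemma 4.3.** *Oracles for all non-dirty boxes can be built in $\tilde O(mk/\theta)$ time.*

*Proof.* We apply Fact 2.3 recursively, starting from the non-dirty children of dirty boxes. We memoize the results, identifying clean nodes of the same type.

A box of size $\lambda$ costs $\tilde O(\lambda)$ time. Its clean side has $\tilde O(k\theta/\lambda+\theta)$ possibilities, and its other side has $\min\{\tilde O(k\theta),O(m/\lambda)\}$ possibilities. The total for each $\lambda$ is $\tilde O(k^2\theta^2+m\theta)=\tilde O(mk/\theta)$. ∎

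### 4.2 Crossing a Box

Let $f$ be a wavefront restricted to the input or the output of a box, and let $\tau\in\{k,\infty\}$. The *$\tau$-list* of $f$ stores the local minima of $f$ of value at most $\tau$, including those at the two ends.

The function $\min_\sigma(f(\sigma)+|d-\sigma|)$, where $\sigma$ ranges over the list, equals $f(d)$ whenever $f(d)\le\tau$ and exceeds $\tau$ elsewhere. Substituting it for $f$ in (2) does not change the $\tau$-list of $g$, and then only listed $\sigma$ matter in (2). Lists can be split, joined, and preprocessed for range minimum queries on the represented function in near-linear time.

**Lemma 4.4** (`Cross`).

(a) *Suppose that we are given $p$ rows of a Monge matrix, each with an additive offset and $\tilde O(1)$-time range minimum queries. After $\tilde O(p+1)$ time, we can answer such queries for their pointwise minimum.*

(b) *Suppose that a function with steps $\pm1$ supports such queries. Then we can compute its $\tau$-list, of length $p'$, in $\tilde O(p'+1)$ time.*

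*Proof.* (a) The difference of any two rows is monotone. We insert the rows in order and keep their lower envelope on a stack, locating each breakpoint by binary search. We then store the minima of the pieces in a range minimum structure.

(b) Find a minimum in the current interval, and stop if its value exceeds $\tau$. Otherwise, report it, find the maximal monotone slopes on its two sides by binary search, and recurse on the parts beyond them. ∎

Thus, a box with an oracle can be crossed in time near-linear in the lengths of its two lists. By *plain propagation* through a box, we mean splitting dirty boxes recursively and crossing all others with Lemma 4.4.

Every entry of an intermediate list is a corner of a box, an entry of one of the two outer lists, or a valley along the cut of a split box. Each vertex belongs to $O(\log m)$ boxes. Up to logarithmic factors, the running time of such a recursion is therefore
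$$\text{(lengths of the outer lists)}+\sum_{B\text{ split}}\big(1+\text{listed valleys along the cut of }B\big).\tag{3}$$

### 4.3 Crossing a Box in the Periodic Case

A dirty box $X\times Y$ is *periodic* if $|X|\ge20\theta^2$ and, for some $R$, both sides are $R$-regular and their four endpoints are calm.

We can test this, and find $R$ and the seams, in $O(\theta^3)$ time. One of the first $3\theta+1$ length-$2\theta$ blocks of $X$ reveals $R$ as its shortest period, and we check each possibility with Fact 2.1(b).

For a dirty box $B'$ inside a periodic box, let $\xi(B')$ be the size of $B'$ if its cut is within $4r^2$ of a seam, and 0 otherwise.

**Lemma 4.5** (`CrossPeriodic`). *Let $B$ denote a periodic box on whose input and output $D$ has $k$-lists of lengths $p$ and $p'$. Given the first list, we can compute the second in time $\tilde O(p+p'+\sum_{B'}(\theta^3+\xi(B')))$, where $B'$ ranges over the dirty boxes in the subtree of $B$, including $B$.*

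*Proof.* Let $f$ be the function represented by the input list, whose entries we call *sources*, and let $g$ be given by (2).

Suppose that a source $\sigma\le j$ is optimal for $j$. By Lemma 3.3(a),
$$f(\sigma)+(j-\sigma)\le g(j)\le f(j)+\rho,$$
so $f$ has at most $\rho/2$ descents between $\sigma$ and $j$. Symmetrically, if $\sigma\ge j$, then $f$ has at most $\rho/2$ ascents between $j$ and $\sigma$.

For a stretch $J$, let $\Sigma_J^{\rightarrow}$ consist of its sources that are separated from its right end by at most $\rho/2$ descents. Let $\Sigma_J^{\leftarrow}$ consist of its sources that are separated from its left end by at most $\rho/2$ ascents. The other sources in $J$ are *safe*. A safe source can be optimal only for outputs in $J$.

All sources in $J$ are congruent modulo $r$. Indeed, they lie on one side of $B$, between two consecutive seams and more than $4r^2$ away from both. That side lies on a calm line, so Lemma 3.2(b), applied to $D$, puts them on main diagonals.

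We run plain propagation through $B$, with $\tau=\infty$, separately for each of the following $O(\theta^2)$ source sets:

1. for each guard, the sources in that guard;
2. for each stretch $J$, the set $\Sigma_J^{\rightarrow}$ and the set $\Sigma_J^{\leftarrow}$;
3. for each stretch, its first safe source $\sigma_L$ alone and its last safe source $\sigma_R$ alone.

The runs of the third kind yield $M(\sigma_L,\cdot)$ and $M(\sigma_R,\cdot)$. By Lemma 3.4, for all safe $\sigma\in J$ and all $j\in J$,
$$M(\sigma,j)=\begin{cases}M(\sigma_L,\,j-\sigma+\sigma_L)&\text{if }j\ge\sigma,\\ M(\sigma_R,\,j-\sigma+\sigma_R)&\text{if }j\le\sigma.\end{cases}$$
So Lemma 4.4(a) applies to the safe sources of $J$ and the outputs in $J$. The function $g$ is the pointwise minimum of these envelopes and of the function represented by the union of the output lists of the other runs. Hence $g$ supports range minimum queries, and Lemma 4.4(b) yields its $k$-list.

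For the running time, we use (3). We count the valleys of all runs along one line, which is either the cut of a box $B'$ or an output side of $B$.

By Lemma 3.3(b), a run of the second or third kind has $O(\theta)$ valleys on this line. A run of the first kind has $O(\theta)$ valleys outside its guard. These counts sum to $O(\theta^3)$.

It remains to count the valleys that runs of the first kind have inside their own guards. The guards are disjoint, so this number is $O(\xi(B'))$ if the line is a cut within $4r^2$ of a seam. Otherwise, the line is calm and more than $4r^2$ away from the parallel input side. Then, all but $O(\theta r^2)$ of its vertices are calm and have no source in their windows. By Lemma 3.2(b), valleys among these vertices are at least $r$ apart. The $O(\theta^2)$ guards have total length $O(\theta^2(r^2+\theta))$, so the count is
$$O\big(\theta r^2+\theta^2+\theta^2(r^2+\theta)/r\big)=O(\theta^3).\qquad∎$$

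### 4.4 The Complete Algorithm

*Proof of Main Theorem 1.* For $k<m^{1/3}$, we use [Koc26], and for $k>m/8$, we use [LV89]. Otherwise, we cover $T$ with $O(n/m)$ fragments of length at most $\frac32m+k$ such that every occurrence lies in one of them. It suffices to process each fragment in expected time $\tilde O(mk/\theta)$.

We apply Lemmas 4.1–4.3. We then propagate the $k$-list of $D$ from the input of the root box to its output as follows.

- A non-dirty box is crossed with its oracle.
- A periodic box is crossed with Lemma 4.5.
- Any other box is split, and its children are processed in order.

The final list determines all $y$ with $D(m,y)\le k$. This holds regardless of the random choices.

We turn to the running time. The periodicity tests cost $\tilde O(k^2\theta^3)$. Whether a box is reached depends only on the cuts of its ancestors. So Lemma 4.2(a) applies to its own cut, conditioned on the box being reached.

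In particular, a dirty box of size $\lambda$ inside a periodic box is cut within $4r^2$ of a seam with probability $O(\theta^3/\lambda)$. Hence $\xi$ has conditional expectation $O(\theta^3)$. The sums in Lemma 4.5 therefore total $\tilde O(k^2\theta^3)$ in expectation.

As in (3), it remains to count the $k$-valleys along the cuts of the boxes that the main recursion splits. We fix a size $\lambda$ and distinguish the two alternatives of Theorem 3.1.

*Boxes satisfying (a).* The cut of such a box $B$ has
$$O\big(\theta^3+\lambda/\theta+|E_\lambda\cap B|/\lambda\big)$$
$k$-valleys in expectation. The number of these boxes is at most $\min\{\tilde O(k^2),O(m^2/\lambda^2)\}$, which is also $\tilde O(mk/\lambda)$. Each vertex lies in $O(1)$ boxes of size $\lambda$. So the total is $\tilde O(k^2\theta^3+mk/\theta)$.

*Boxes satisfying (b).* Call a position of $P$ or $T$ *exposed* if the length-$2\lambda$ fragment centered at it is $R$-regular for some $R$ for which the position is not calm. Any $\lambda$ consecutive positions contain $O(\theta^3)$ exposed ones. Indeed, their fragments pairwise overlap in at least $\lambda$ letters, so they share $R$ up to rotation. All of them thus lie within $4r^2$ of the seams of one such fragment.

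A split box satisfying (b) has regular sides of length at least $\lambda/6\ge20\theta^2$, but it is not periodic. So one of its four endpoints is exposed. The ends of $P$ and $T$ are not exposed, so this endpoint is the cut of a dirty node of length $\Omega(\lambda)$.

Each such cut is exposed with probability $O(\theta^3/\lambda)$. There are $\tilde O(k)$ such cuts, and each borders $\tilde O(k)$ dirty boxes. The cut of each of these boxes has $O(\lambda)$ vertices. The expected total is $\tilde O(k^2\theta^3)$.

Summing over the $O(\log m)$ sizes gives $\tilde O(k^2\theta^3+mk/\theta)=\tilde O(mk/\theta)$. ∎

## 5 A Lower Bound for Pattern Matching with Edits

The notation of this section is independent of Sections 3 and 4. We prove the following reduction.

**Theorem 5.1.** *Let $A,C,B,B'\subseteq\{0,1\}^d$ satisfy $|A|=|C|=N$ and $|B|=|B'|=v$, where $9\le v\le N^{1/3}$. There is a threshold $k$ with $N\le k\le N(d\log N)^{O(1)}$ such that, for any $F>k$, we can construct in near-linear time three pairs $(P,T)$ with the following properties.*

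- *We have $m\le n=O(m)$ and $Fv^3\le m\le Fv^3(d\log N)^{O(1)}$.*
- *The four sets contain an orthogonal quadruple if and only if $\mathrm{Occ}_k(P,T)\ne\emptyset$ for one of the pairs.*

### 5.1 Testing a Quadruple within One Period

**Blocks.** Let $\Gamma$ be an ordered alphabet, and let $G$ list its letters in order. The *block* with *label* $S\subseteq\Gamma$ consists of $G$, then the letters of $S$ in order, and then a terminator $\bullet$. The *blank* block $O$ has the empty label and length $\beta:=|\Gamma|+1$.

Suppose that we embed a block greedily, as a subsequence, into a sequence of blocks, starting at a block boundary. It consumes exactly one block if its label is contained in the label of that block. Otherwise, it consumes exactly two, because its remaining letters fit into the next copy of $G$.

Write $B=\{b_0,\dots,b_{v-1}\}$ and $B'=\{b'_0,\dots,b'_{v-1}\}$. We use the following *special* blocks, where $t\in[0..d)$, $i,i'\in[0..v)$, and $e\in[-1..5]$: the *demands* $(t,i)$, the *supplies* $(t,i',e)$, and $10d$ *fillers*.

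Give the special blocks distinct binary identifiers of a common length $O(\log(vd))$. The *code* of a block is the set of pairs (position, bit) of its identifier. Let $\Gamma$ consist of two letters $\alpha,\zeta$ and of disjoint copies $\Gamma_0,\dots,\Gamma_{d-1},\Gamma_*$ of the set of all such pairs. The labels are as follows.

- A filler has its code in $\Gamma_*$.
- Demand $(t,i)$ has its code in $\Gamma_t$, and also $\zeta$ if $b_i[t]=1$.
- Supply $(t,i',e)$ has its code in $\Gamma_*$ and all of $\Gamma_t$. It also has $\zeta$, unless $e=4$ and $b'_{i'}[t]=1$.

Among distinct special blocks, the only containments of labels are those of demand $(t,i)$ in supply $(t,i',e)$. Such a containment holds unless $e=4$ and $b_i[t]=b'_{i'}[t]=1$.

**Periods.** Set
$$V:=8vd+5d+2,\qquad W:=(v^2+1)V,\qquad \Lambda:=(d+1)(v^2+2).$$
The *layer* $L_t$ consists of $W$ blocks, indexed from 0. Demand $(t,i)$ has index $i(V-1)$, and supply $(t,i',e)$ has index
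$$(i'+1)vV+6d-4+t(8v-5)+e.$$
All other blocks are blank. These indices are distinct and smaller than $W$, and all demands precede all supplies.

A *step* $h\in[0..\Lambda)$ is a *test* if $1\le h\le v^2$. Define *offsets* by $o_0:=0$ and
$$o_{h+1}:=\begin{cases}o_h+V&\text{if $h$ is a test,}\\ o_h+V+d-1&\text{otherwise.}\end{cases}$$
Set $q:=o_\Lambda=\Theta(d^2v^3)$.

Let $\Phi$ and $\Phi'$ each list $5d$ of the fillers, so that every filler is used once. *Pattern periods* and *text periods* are
$$X(a):=G\alpha{\bullet}\cdot\Phi\cdot\prod_{t=0}^{d-1}\big(O^{2a[t]}L_t\,O^{2-2a[t]}\big)\cdot O^{w}\cdot\Phi',$$
$$Y(c):=G\#{\bullet}\cdot\Phi\cdot\prod_{t=0}^{d-1}\big(O^{4-2c[t]}L_t\,O^{2+2c[t]}\big)\cdot O^{w}\cdot\Phi'.$$
Here, $\#\notin\Gamma$ is a marker letter that we specify later. The first block of a period is its *header*. In greedy embeddings, a text header behaves like a blank block.

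We choose $w$ so that $Y(c)$ has $q$ blocks. This is possible because $q\ge\Lambda V\ge dW+16d+1$. Then $X(a)$ has $q-4d$ blocks, of which $s:=8vd+10d+1=V+5d-1$ are not blank. Observe that $X(a)$ becomes a subsequence of any $Y(c)$ once the letter $\alpha$ in its header is replaced with $\#$.

We associate each test $h$ with the unique pair $(i,i')$ that satisfies $h-1=vi'+v-1-i$.

**Lemma 5.2.** *Consider a sequence of text periods, one of which is $Y(c)$. Embed $X(a)$ greedily, starting at block $o_h+\eta\ge0$ of $Y(c)$, where $\eta\in\{0,-1\}$. Counted in blocks from the start of the next period, the embedding ends*

- *at $o_{h+1}+\eta-1$ if $h$ is a test, and $\eta=-1$ or $(a,c,b_i,b'_{i'})$ is orthogonal;*
- *at $o_{h+1}+\eta$ in all other cases.*

*Proof.* Set $o:=o_h+\eta$. A *hit* is a non-blank pattern block that consumes only one text block. The header is never a hit. With $\mu$ hits in total, the embedding ends at
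$$o-4d+s-\mu=o+V+d-1-\mu.$$
We determine the hits from left to right. Inductively, there is at most one hit per layer, and there are none outside the layers.

Consider a special block with index $x$ in $X(a)$ and index $y$ in $Y(c)$. Suppose that it is preceded by $\nu$ non-blank blocks and by $\mu$ hits. It is compared with the text block at index $o+x+\nu-\mu$. We claim that this index lies strictly between $y$ and $y+q$, that is,
$$0<o+\nu-\mu-(y-x)<q.$$
We always have $0\le y-x\le4d$.

- For the lower bound, blocks of $\Phi$ have $y-x=\mu=0$ and $\nu\ge1$. Later blocks have $\nu>5d$ and $\mu\le d$.
- For the upper bound, note that $o\le o_{\Lambda-1}=q-s+4d$. Blocks of $\Phi'$ have $y-x=4d$ and $\nu<s$. Earlier blocks have $\nu<s-5d$.

So no special block meets a copy of itself. A hit can only be a demand $(t,i)$ that meets a supply $(t,i',e)$ of $Y(c)$. Substituting the indices, we find that this meeting happens exactly when
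$$e=(o-o_1)-(vi'+v-1-i)V+(t-\mu)+2a[t]+2c[t].\tag{4}$$
The last three terms of (4) sum to a value in $[-1..d+3]$.

If $h=0$, then $o-o_1=-V-d+1$. If $h>v^2$, then $o-o_1\ge v^2V-1$. In both cases, (4) has no solution with $e\in[-1..5]$, so there are no hits.

If $h$ is a test, then $o-o_1=(h-1)V+\eta$, and only the pair $(i,i')$ associated with $h$ can satisfy (4). For this pair, (4) reads
$$e=\eta+\varphi+2a[t]+2c[t],$$
where $\varphi$ counts the earlier layers without a hit.

If $\eta+\varphi=\pm1$, then $e$ is odd and lies in $[-1..5]$, so layer $t$ has a hit. If $\eta+\varphi=0$, then layer $t$ has a hit unless all four vectors equal 1 at coordinate $t$. Hence, there are $d$ hits if $\eta=-1$ or the quadruple is orthogonal, and exactly $d-1$ hits otherwise. ∎

### 5.2 The Reduction

Set
$$z:=\lceil7N/v\Lambda\rceil,\qquad M_0:=N+z(\Lambda+1),\qquad M:=N+2M_0.$$
Let $a_{M_0},\dots,a_{M_0+N-1}$ list $A$, and let $c_1,\dots,c_N$ list $C$. At all other integer indices, repeat one fixed vector of the respective set.

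Let $Y_j$ denote $Y(c_j)$ with the marker $\#_{j\bmod3z}$, where $\#_0,\dots,\#_{3z-1}$ are distinct letters. All $Y_j$ have the same length $\ell=\Theta(q\beta)$. Define
$$P_0:=X(a_0)\cdots X(a_{M-1}),\qquad T_\delta:=Y_\delta\cdots Y_{\delta+M+z-1},$$
$$\Delta:=|T_\delta|-|P_0|=4d\beta M+z\ell,\qquad k:=\Delta+M-z\Lambda-1.$$
Since $v^3\le N$, we have $N\le M\le k=O(Nd^2\beta)$. Moreover, $\ell\ge8vd\Lambda\beta$, $M\le3N+4z\Lambda$, and $v\ge9$ give
$$z\ell\ge9d\beta M.\tag{5}$$

**Lemma 5.3.** *If there is no orthogonal quadruple, then $\delta_E(P_0,T_\delta)>k$ for every $\delta$.*

*Proof.* We work in the bi-infinite text $\cdots Y_0Y_1\cdots$. For $u=j\Lambda+h$ with $h\in[0..\Lambda)$, let $w_u$ be the starting position of block $o_h$ of $Y_j$. Let $\gamma_u(x)$ be the end of the greedy embedding of $P_0[0..x)$ that starts at $w_u$.

By Lemma 5.2, each pattern period leads from $w_u$ to $w_{u+\Lambda+1}$. Thus $\gamma_u(|P_0|)=w_{u+M(\Lambda+1)}$. In particular, embeddings for different $u$ never merge. It follows that $\gamma_{u-1}(x+1)\le\gamma_u(x)$, since otherwise both embeddings would match $P_0[x]$ with the same text position.

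By induction on $x$, if $P_0[0..x)$ with $e$ letters deleted embeds between $w_u$ and a position $y$, then $y\ge\gamma_{u-e}(x)$. For a kept letter, this follows from the greedy choice. For a deleted letter, it follows from the inequality above.

Taking $u=\delta\Lambda$ and $y=w_{(\delta+M+z)\Lambda}$, we get $e\ge M-z\Lambda$. So an alignment of $P_0$ and $T_\delta$ matches at most $|P_0|-M+z\Lambda$ letters. Its cost is at least the number of unmatched letters of $T_\delta$, which is at least $\Delta+M-z\Lambda>k$. ∎

**Lemma 5.4.** *If there is an orthogonal quadruple, then $\delta_E(P_0,T_\delta)\le k$ for some multiple $\delta$ of $z$ with $-2M\le\delta\le0$ and $\delta+M+z>N$.*

*Proof.* We combine three kinds of moves, none of which deletes a letter.

- A *rest* embeds one pattern period into one text period, using one substitution.
- A *drift* embeds $\Lambda$ pattern periods into $\Lambda+1$ text periods without substitutions. It exists by Lemma 5.2, applied for $h=0,\dots,\Lambda-1$, because we may always skip text letters.
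- A *long drift* embeds $\Lambda+1$ pattern periods into $\Lambda+2$ text periods without substitutions.

A long drift exists if one of its tests sees an orthogonal quadruple. From that test on, we apply Lemma 5.2 with $\eta=-1$, which leaves one text block unused after $\Lambda$ periods. The next pattern header consumes this block and the following text header. The remainder of that pattern period embeds into the remainder of that text period.

Suppose that the quadruple consists of $a_i$ with $i\in[M_0..M_0+N)$, of $c_j$ with $j\in[1..N]$, and of the pair associated with test $h$. Set $u:=(j-i)\bmod z$ and $\delta:=j-i-u$. Then $\delta$ has the claimed properties.

We perform $u$ drifts, a long drift starting at pattern period $i-h$, and then $z-u-1$ further drifts. The choice of $M_0$ leaves room for all of them. All other periods rest. Step $h$ of the long drift embeds $X(a_i)$ starting in $Y_{\delta+i+u}=Y_j$, as required. The alignment has $\Delta$ insertions and $M-z\Lambda-1$ substitutions. ∎

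*Proof of Theorem 5.1.* Let $\bar Y_j$ be the text period with the marker of $Y_j$ and the fixed vector of $C$. Set $T:=Y_{-2M-F}\cdots Y_{2M+F}$. For each $\delta_0\in\{0,z,2z\}$, define
$$P:=\bar Y_{\delta_0-F}\cdots\bar Y_{\delta_0-1}\cdot P_0\cdot\bar Y_{\delta_0+M+z}\cdots\bar Y_{\delta_0+M+z+F-1}.$$
Both strings have length $\Theta(F\ell)$, as claimed.

If an orthogonal quadruple exists, take $\delta$ from Lemma 5.4 and $\delta_0:=\delta\bmod3z$. The two flanks of $P$ then match the periods around $T_\delta$ exactly, so $P$ has a $k$-error occurrence.

Conversely, consider a $k$-error occurrence. As $F>k$, each flank has a period that is matched exactly. Because of its marker, it is matched with a period of $T$ whose index is the same modulo $3z$.

Consider the parts of $P$ and $T$ between these two matches. Their lengths differ by $|\Delta+3z\ell t|$ for some integer $t$. By (5), this exceeds $k$ unless $t=0$.

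Thus, the two parts have the form $UP_0U'$ and $U_1T_\delta U_1'$, where $|U|=|U_1|$ and $|U'|=|U_1'|$. Removing equally long prefixes or suffixes never increases the edit distance. So $\delta_E(P_0,T_\delta)\le k$, and Lemma 5.3 yields an orthogonal quadruple. ∎

*Proof of Main Theorem 2.* Consider a 4-OV instance with $d=N^{o(1)}$. If $\kappa\ge1/2$, set $v:=\lfloor N^{(1/\kappa-1)/3}\rfloor$ and $F:=k+1$. Otherwise, set $v:=\lfloor N^{1/3}\rfloor$ and $F:=\lceil N^{1/\kappa-1}\rceil$. Cover two of the four sets with groups of size $v$, and apply Theorem 5.1 to each of the $O(N^2/v^2)$ pairs of groups.

In both cases, $k=N^{1+o(1)}$ and $m=N^{1/\kappa+o(1)}\le(Nv)^{2-\Omega(1)}$. Moreover,
$$\min\{k^{8/3},k^{4/3}m^{2/3}\}=(Nv)^{2+o(1)}.$$
An algorithm with the stated running time would therefore solve 4-OV in $N^{4-\Omega(1)}$ time. ∎
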